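\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\wt}{\widetilde}
\newcommand{\fa}{\mathfrak{a}}

\begin{document}
\title{\large Curves of genus at most two on a general quintic threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the strong form of the Clemens conjecture from rational curves to curves of geometric genus one and two, in degrees up to $17$. On a general quintic threefold, the integral nonplanar curves of degree at most $17$ and geometric genus at most $2$ are finite in number, smooth, and infinitesimally rigid. The bound on the genus is optimal. We also prove two results in all degrees. We determine the nonplanar curves of genus at most $2$ in hyperplane sections of a very general quintic, and we show that a complete family of smooth curves of genus at most $2$ on it can exist only in degree $25$.
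\end{abstract}

\section*{Introduction}

The Clemens conjecture \cite{Cl} predicts that a general quintic threefold $F\subset\PP^4$ carries finitely many smooth rational curves of each degree. Its strong form adds that they have normal bundle $\OO(-1)\oplus\OO(-1)$, and that the only singular rational curves on $F$ are the six-nodal plane quintics. In degrees at most $9$ this is due to Katz \cite{K}, Nijsse \cite{N}, and Johnsen and Kleiman \cite{JK1}. Cotterill \cite{Cot1,Cot2} proved it in degrees $10$ and $11$. Ballico and Fontanari \cite{BF} proved finiteness for smooth rational curves of degree $12$.

Curves of every genus on $F$ have expected dimension zero, so it is natural to ask whether rationality is needed. Knutsen \cite{Kn} constructed isolated smooth curves of low genus on $F$, but the existence of one isolated curve says nothing about the others. Plane curves have to be set aside: by imposing nodes on the six-dimensional family of plane sections one obtains singular curves of genus one and two that move. We show that up to genus two, and in degrees up to $17$, all exceptions are planar.

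Let $M_{d,g}$ be the locus, in the Chow variety of $\PP^4$, of integral curves of degree $d$ and \emph{geometric} genus $g$ that lie in no plane. For $g\le2$ it is empty unless $d\ge g+3$. Put
\[
\Phi_{d,g}:=\{(C,F)\in M_{d,g}\times\PP^{125}\mid C\subset F\}.
\]

\begin{thm}\label{main}
Let $g\le 2$ and $g+3\le d\le 17$. Exactly one irreducible component of $\Phi_{d,g}$ dominates $\PP^{125}$. On a general quintic $F$, the integral nonplanar curves of degree $d$ and geometric genus $g$ form a finite nonempty set. Each of them is smooth and satisfies
\[
H^0(N_{C/F})=H^1(N_{C/F})=0\qquad\text{and}\qquad H^1(\II_C(5))=0 .
\]
\end{thm}

The theorem fails in genus three, already in degree six (Proposition~\ref{sharp}). For $g=0$, together with the description of planar rational curves in \cite{JK1}, it recovers the assertions of \cite{Cot2} about integral curves on a general quintic. Its main new content is the case of genus one and two.

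\medskip\noindent{\bf NB:} One cannot ask for the incidence scheme to be irreducible. For $g=0$ and $d\ge12$ it has components that do not dominate $\PP^{125}$ \cite{JK2}.

\medskip
Every curve of degree at most $17$ lies on a hypersurface $G$ of degree $k\le4$. For nondegenerate curves the proof has two steps.
\begin{enumerate}
\item[(i)] If $C$ deforms with the general quintic, a comparison of Hilbert functions shows that the corresponding curves inside a \emph{fixed} $G$ form a family of dimension at least about $(5-k)d$.
\item[(ii)] Such a family either has exactly the expected dimension and smooth general member, or its members move in large families on surfaces. We rule out the surfaces.
\end{enumerate}
Counts on hyperquadrics already occur in \cite{Cot2,BF}. The principle that excess families on a Fano variety are explained by subvarieties whose adjoint bundles fail to be positive comes from the geometric Manin program \cite{LT,LRT}.

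Degenerate curves need a different, infinitesimal argument, in the tradition of \cite{Cl2}. It works in every degree.

\begin{thm}[Linearly degenerate curves]\label{degen}
On a very general quintic, every integral curve of geometric genus at most $2$ that spans a hyperplane is a twisted cubic, a smooth elliptic quartic, or a smooth quintic of genus two.
\end{thm}

We have not proved Theorem~\ref{main} for $d>17$, where a curve need not lie on a quartic, and we do not treat reducible curves. In higher degrees we have the following weak form of finiteness. Its proof is a Chern class computation of the kind used in \cite{CR} for space curves.

\begin{thm}[Complete families]\label{complete}
Let $F$ be a very general quintic. If the Hilbert scheme of smooth connected curves of degree $d$ and genus $g$ on $F$ contains a complete curve, then $d\ge25$. If moreover $g\le2$, then $d=25$.
\end{thm}

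We work over $\mathbb C$. \emph{General} means outside a proper Zariski-closed subset, and \emph{very general} means outside countably many of them. Curves are integral, $\wt C$ is the normalization of $C$, $g$ is its genus, and $H$ denotes a hyperplane or its class. In Sections~\ref{s1}--\ref{s3} we assume $g\le2$.

\section{Families of curves on surfaces and threefolds}\label{s1}

\subsection{First properties}

A \emph{family} of curves is an irreducible locally closed subset of a Chow variety. If $f\colon\wt C\to Y$ is birational onto its image and $Y$ is smooth, let $N_Y$ be the quotient of $f^*T_Y/T_{\wt C}$ by its torsion. It is a vector bundle of degree $-K_Y\cdot C+2g-2-t$, where $t$ is the length of the torsion. We use the following standard consequence of generic smoothness (see \cite{AC}).

\begin{fact}\label{tangent}
At a general member of a family $\FF$ of curves on $Y$, the tangent space $T\FF$ injects into $H^0(N_Y)$. If it generates a subsheaf of rank $r$, then $\FF$ sweeps out a variety of dimension $r+1$.
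\end{fact}

For an integral surface $\Sigma\subset\PP^4$, let $\wt\Sigma$ be the minimal resolution of its normalization, and write $K_\Sigma$ for the canonical class of $\wt\Sigma$. Curves not contained in the singular locus are identified with their strict transforms. By Fact~\ref{tangent} and Riemann--Roch, a family of curves of genus $g$ on $\Sigma$ has dimension at most
\begin{equation}\label{surfdim}
\max\{g,\ -K_\Sigma\cdot C+g-1\}.
\end{equation}

No $(-1)$-curve of $\wt\Sigma$ has degree zero, so the cone theorem gives the following.

\begin{fact}\label{tri}
If $\Sigma$ is nondegenerate, then one of the following holds.
\begin{enumerate}
\item[(a)] $K_\Sigma+H$ is nef.
\item[(b)] $(\wt\Sigma,H)=(\PP^2,\OO(2))$.
\item[(c)] $\Sigma$ is a scroll of degree $\delta\ge3$: that is, $\wt\Sigma$ is a $\PP^1$-bundle over a curve of some genus $q$, and the fibers map to lines.
\end{enumerate}
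\end{fact}

For a nondegenerate curve $C$ of degree $d$ on $\Sigma$, we have $-K_\Sigma\cdot C\le d$ in case (a) and $-K_\Sigma\cdot C=3d/2$ in case (b). In case (c),
\begin{equation}\label{scroll}
-K_\Sigma\cdot C=2d-a(\delta+2q-2),
\end{equation}
where $a\ge1$ is the degree of $C$ over the base. Here $q\le g$, with equality if $a=1$.

\begin{lem}\label{anti}
We have $-K_\Sigma\cdot C\le 2d-1$. If $d\ge5$ and $-K_\Sigma\cdot C\ge 2d-2g$, then $g\ge1$ and $\deg\Sigma\le4$.
\end{lem}

\begin{proof}
The first assertion is clear, and it gives $g\ge1$ in the second. There case (a) would force $d\le4$. In case (c) we get $a(\delta+2q-2)\le2g$. If $a=1$ this says $\delta\le2$, which is false. Hence $a\ge2$ and $\delta\le4$.
\end{proof}

\subsection{Large families on a threefold}

\begin{lem}\label{dich}
Let $G\subset\PP^4$ be an integral hypersurface and $Y\to G$ a resolution. Let $\FF$ be a family of dimension $\phi\ge10$ of curves of genus $g\le2$ on $G$, with general member $C$. If $\FF$ covers $G$, assume that $\phi\ge-K_Y\cdot C$. Then one of the following holds.
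\begin{enumerate}
\item[(i)] $\FF$ covers $G$, $\phi=-K_Y\cdot C$, and $\wt C\to Y$ is an embedding. If moreover $Y\to\PP^4$ is unramified in codimension one, then $C$ is smooth.
\item[(ii)] $C$ is a general member of a family sweeping out a surface $\Sigma\subset G$, and
\[
-K_\Sigma\cdot C\ \ge\ \phi+1-g-n\ \ge\ \phi-2g
\]
for an integer $0\le n\le g+1$. If $n>0$, then the surfaces $\Sigma$ cover $G$ as $C$ varies.
\end{enumerate}
\end{lem}

\begin{proof}
If $\FF$ sweeps out a surface, then \eqref{surfdim} gives (ii) with $n=0$. Assume that $\FF$ covers $G$, so that $T\FF$ generically generates $N=N_Y$.

Suppose first that $H^1(N(-D))=0$ for every effective divisor $D$ of degree two. Then $\phi\le h^0(N)=-K_Y\cdot C-t$. Hence $t=0$, $\phi=-K_Y\cdot C$ and $T\FF=H^0(N)$. The evaluation maps to $Y$ and to $Y\times Y$, at one point and at two distinct points, are therefore submersions. So the general curve avoids any given subset of codimension two in $Y$, and its pairs of distinct points avoid any given subset of codimension three in $Y\times Y$. Taking the diagonal shows that $\wt C\to Y$ is an embedding. For the last assertion of (i), take the ramification locus of $Y\to\PP^4$, and the set of pairs of points outside it that have the same image.

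Otherwise Serre duality gives a nonzero map $N\to K_{\wt C}(D)$. Let $n$ be the dimension of the image of $T\FF$ in $H^0(K_{\wt C}(D))$, so that $1\le n\le g+1$. Let $x$ be a general $n$-tuple of points of $C$, and let $\FF_x$ be the component through $C$ of the locus of members passing through $x$. It has dimension at least $\phi-2n$, and $C$ is a general member of it. Its tangent vectors vanish at $x$, so they map to zero in $H^0(K_{\wt C}(D))$. They thus generate a sheaf of rank one, and $\FF_x$ sweeps out a surface $\Sigma_x$.

Let $y$ be a second general $n$-tuple. The members of $\FF_x$ through $y$ form a family of dimension at least $\phi-3n\ge1$, which lies on both $\Sigma_x$ and $\Sigma_y$. So $\Sigma=\Sigma_x$ is independent of $x$. In particular it is smooth at the points of $x$, and
\[
\phi-2n\le h^0(N_{\wt\Sigma}(-x))\le -K_\Sigma\cdot C+g-1-n .
\]
Here the line bundle is nonspecial because $\phi-2n>g$. This is (ii).
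\end{proof}

\section{Nondegenerate curves}\label{s2}

\subsection{Initial reductions}\label{red}

Let $\Phi\subset\Phi_{d,g}$ be an irreducible $\mathrm{PGL}(5)$-invariant subvariety that dominates $\PP^{125}$. Let $M$ be its image in $M_{d,g}$, let $C$ be a very general member of $M$, and let $h$ be the Hilbert function of $C$. The quintics containing $C$ form a $\PP^{125-h(5)}$, so
\begin{equation}\label{dom}
\dim M\ge h(5).
\end{equation}
Moreover $C$ lies on a smooth quintic $F$. By the Lefschetz theorem, $F$ contains no surface of degree less than five.

\begin{prop}\label{key}
If $C$ is nondegenerate and $d\le17$, then $C$ is smooth and $H^1(\II_C(5))=0$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}, given Proposition~\ref{key} and Theorem~\ref{degen}]
Since $d>2g-2$, the Hilbert scheme of smooth curves of degree $d$ and genus $g$ in $\PP^4$ is smooth and irreducible of dimension $5d+1-g$. Over its open subset where $H^1(\II_C(5))=0$, the incidence scheme is a projective bundle $\Phi^0$. It is smooth and irreducible of dimension $125$.

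By the two quoted results, the general point of every dominating component of $\Phi_{d,g}$ lies in $\Phi^0$. (The curves in Theorem~\ref{degen} are projectively normal.) A dominating component exists by \cite{K} and \cite[Thm.~1.2]{Kn}. Hence the closure of $\Phi^0$ is the only one, and the complement of $\Phi^0$ does not dominate. By generic smoothness, $\Phi^0$ is \'etale over the general $F$, so $H^0(N_{C/F})=0$. Finally, $\chi(N_{C/F})=0$.
\end{proof}

For the rest of this section, $C$ is nondegenerate and $d\le17$. Suppose that $C$ lies on an integral hypersurface of degree $k\le4$. Over a dense open subset of $M$, the pairs $(C,G)$ with $G\in|\II_C(k)|$ form an irreducible variety. Let $\kappa$ be the codimension of its image in $|\OO_{\PP^4}(k)|$. Take a very general pair $(C,G)$, and let $\FF$ be the component through $C$ of the fiber over $G$. By \eqref{dom}, its dimension is
\begin{equation}\label{phi}
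\phi=\kappa+\dim M-h(k)\ \ge\ \kappa+h(5)-h(k).
\end{equation}
If $G$ has canonical singularities and $\FF$ covers $G$, then on any resolution $Y$,
\begin{equation}\label{can}
-K_Y\cdot C\le(5-k)d .
\end{equation}
When $G$ is smooth we take $Y=G$, unless we say otherwise. Since the pair is very general, any surface between $C$ and $G$ deforms along with it. We use this tacitly in dimension counts.

\subsection{Hyperplane sections}

Let $\Gamma$ be a general hyperplane section of $C$, with Hilbert function $h_\Gamma$. We have $h(j)-h(j-1)\ge h_\Gamma(j)$, with equality exactly when $H^0(\II_C(j))\to H^0(\II_\Gamma(j))$ is onto. Uniform position \cite[Ch.~III]{ACGH} gives
\begin{equation}\label{cast}
h_\Gamma(i+j)\ge\min\{d,\ h_\Gamma(i)+h_\Gamma(j)-1\},\qquad h_\Gamma(j)\ge\min\{d,3j+1\}.
\end{equation}

\begin{lem}\label{lowdeg}
Suppose that $d\ge11$, or that $d\ge8$ and $C$ lies on no quadric. Then $C$ lies on no surface of degree at most $4$.
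\end{lem}

\begin{proof}
Suppose that it lies on an integral one, $\Sigma$. A general hyperplane section $E$ of $\Sigma$ has arithmetic genus at most one, so $C$ is not in the singular locus of $\Sigma$. If $E$ has geometric genus one, then it is a complete intersection of two quadrics, and so is $\Sigma$. Otherwise $\Sigma$ is a rational scroll or a Veronese surface, by Fact~\ref{tri}. From \eqref{surfdim} and \eqref{scroll} we obtain these upper bounds.
\[
\begin{array}{l|cc}
\Sigma&\text{parameters for }\Sigma&\text{parameters for }C\subset\Sigma\\ \hline
\text{cubic scroll}&18&2d-1\\
\text{rational quartic scroll}&23&2d-3\\
\text{Veronese surface}&21&3d/2+1\\
\text{sectional genus one}&26&2d-4
\end{array}
\]
Thus $\dim M\le2d+22$, and $\dim M\le 2d+17$ if $\Sigma$ is a cubic. We show that $h(5)$ is larger, contradicting \eqref{dom}.

If $8\le d\le10$ and $h(2)=15$, then $h(5)\ge15+3d\ge2d+23$. Now let $d\ge11$. If $\Sigma$ is a cubic, then $d\le15$ because $\Sigma\not\subset F$, and
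\[
h(5)\ge1+4+7+10+(d-2)+d=2d+20 .
\]
If $\Sigma$ is a quartic, B\'ezout's theorem on $E$ gives $h_\Gamma(2)\ge8$, and $h_\Gamma(3)\ge12$ when $d\ge13$. By \eqref{cast}, $h_\Gamma(3)\ge11$, $h_\Gamma(4)\ge\min\{d,15\}$ and $h_\Gamma(5)=d$. Summing gives $h(5)\ge2d+23$.
\end{proof}

\begin{lem}\label{growth}
We have $h(4)-h(3)\ge d$ and $h(5)-h(4)\ge d$. If equality holds in the second inequality, then $H^1(\II_C(5))=0$ and $h(5)=5d+1-p_a(C)$.
\end{lem}

\begin{proof}
We claim that $h_\Gamma(4)=d$. If not, \eqref{cast} shows that $d\ge14$ and that $\Gamma$ lies on two independent quadrics. By uniform position, $\Gamma$ then lies on a curve $E$ that is a twisted cubic or an integral complete intersection of two quadrics. By B\'ezout's theorem, the ideals of $\Gamma$ and $E$ agree in degrees at most $3$. Since $E$ is arithmetically Cohen--Macaulay, the Artinian reduction of $\Gamma$ has no socle in degrees at most $2$. Equivalently, $H^1_*(\II_\Gamma)$ has no socle in degrees at most $1$.

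The Socle Lemma of Huneke and Ulrich \cite{HU}, applied to $H^1_*(\II_C)$, says that if $H^0(\II_C(j))\to H^0(\II_\Gamma(j))$ is not onto, then $H^1_*(\II_\Gamma)$ has a nonzero socle element of degree less than $j$. So both quadrics lift to quadrics containing $C$. This contradicts Lemma~\ref{lowdeg} and proves the claim.

The two inequalities follow, and $\II_\Gamma$ is $5$-regular. If $h(5)-h(4)=d$, then $H^0(\II_C(j))\to H^0(\II_\Gamma(j))$ is onto for $j=5$, hence for all $j\ge5$. The maps $H^i(\II_C(j-1))\to H^i(\II_C(j))$ are then injective for $j\ge5$ and $i=1,2$. By Serre vanishing, all these groups are zero.
\end{proof}

We now prove Proposition~\ref{key} in four cases, which cover all possibilities.

\subsection{Curves on hyperquadrics}

Integral quadrics have canonical singularities, so \eqref{can} applies with $k=2$.

\medskip\noindent{\bf Case 1: $d\le10$ and $C$ lies on a quadric.}
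Here $h_\Gamma(3)=d$, so \eqref{phi} gives $\phi\ge3d+\kappa$. Alternative (ii) of Lemma~\ref{dich} contradicts Lemma~\ref{anti}, because $3d-4>2d-1$. So (i) holds, and $\phi\le 3d$. It follows that $\kappa=0$, that $G$ and $C$ are smooth, and that $h(5)-h(4)=d$. We conclude by Lemma~\ref{growth}.

\medskip\noindent{\bf Case 2: $d\ge11$, and $C$ lies on a cubic but on no integral cubic.}
We show that this case does not occur. By Lemma~\ref{lowdeg}, $C$ lies on exactly one quadric $G$, so $h(2)=14$ and $h(3)=30$. With $k=2$, Lemma~\ref{growth} gives
\[
\phi\ge\kappa+h(5)-14\ge\kappa+2d+16 .
\]
As in Case 1, $\phi\le3d$. Hence $d\ge16$, $\kappa\le1$ and $h(5)\le3d+14$.

We claim that $p_a(C)\le3$. If $\phi=3d$, apply Lemma~\ref{dich} with $Y=G$, or with a small resolution if $G$ has rank four. It shows that $C$ is smooth. Otherwise $d=17$, $\phi=50$, and $G$ is smooth. Suppose that $C$ has a point $x$ of multiplicity $m\ge2$. The members of $\FF$ singular at $x$ form a family of dimension at least $47$. On the blow-up $Y$ of $G$ at $x$ they have anticanonical degree $51-2m\le47$. Alternative (ii) is again impossible, so $m=2$ and the strict transform of $C$ is smooth. Thus $p_a(C)=g+1$, and the claim holds.

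Now $5d+1-p_a(C)>3d+14$, so Lemma~\ref{growth} forces $h(5)-h(4)>d$. The only possibility left is $d=17$, $h(4)=47$, $h(5)=65$. Let $\ell,\ell'$ be general linear forms, and let $B$ be the homogeneous coordinate ring of $C$ modulo $\ell$. Then $\dim B_4=17$ and $\dim B_5=18$. In degree four $B$ agrees with the coordinate ring of $\Gamma$, so $\ell'$ is injective on $B_4$. Thus the quintics through $C$ cut out a system of codimension one on a general plane.

This system has no base point, because a single base point would come from a plane contained in $F$. A base-point-free system of plane quintics of codimension one generates all sextics. Hence $\ell'\colon B_{j-1}\to B_j$ is onto for $j\ge6$, and $h(14)\le65+9\cdot18=227$. But $C$ is $15$-regular by \cite{GLP}, so $h(14)=239-p_a(C)\ge236$. This is a contradiction.

\subsection{Curves on hypercubics}

\noindent{\bf Case 3: $C$ lies on an integral cubic, and either $d\ge11$ or $C$ lies on no quadric.}
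A curve on no quadric has $2d+1-g\ge15$. So in this case $d\ge7$, and $d\ge8$ if $g\ge1$. With $k=3$ we have $\phi\ge2d+\kappa$.

If $G$ is canonical, the hypothesis of Lemma~\ref{dich} holds by \eqref{can}. If not, Lemma~\ref{cubics} gives $\kappa\ge16$ and a resolution with $-K_Y\cdot C\le3d-1\le2d+16$, so the hypothesis holds again. Alternative (ii) is excluded by Lemmas~\ref{anti} and~\ref{lowdeg}.

Thus (i) holds, and all these inequalities are equalities. In particular $h(5)-h(4)=d$. Either $\kappa=0$ and $G$ is smooth, or $G$ is not canonical and $\kappa=16$. In both cases $Y\to\PP^4$ is unramified in codimension one (Lemma~\ref{cubics}), so $C$ is smooth. We conclude by Lemma~\ref{growth}.

\subsection{Curves on hyperquartics}

\noindent{\bf Case 4: $C$ lies on no cubic.}
Then $12\le d\le17$. Since $h(4)\le4d+1<70$, the curve lies on a quartic, which is necessarily integral. With $k=4$ we have
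\[
\phi\ge d+\kappa .
\]

First, $G$ is canonical. Otherwise Lemma~\ref{quartics} shows that $\phi>2d$, and that $\phi>-K_Y\cdot C$ if $\FF$ covers $G$. So alternative (ii) of Lemma~\ref{dich} holds with $-K_\Sigma\cdot C>2d-2g$, contradicting Lemmas~\ref{anti} and~\ref{lowdeg}.

Hence Lemma~\ref{dich} applies. If (i) holds, then $\kappa=0$, both $G$ and $C$ are smooth, and $h(5)-h(4)=d$, so we are done. It remains to exclude (ii). By Lemma~\ref{lowdeg}, the surface $\Sigma$ is of type (a) or (c) in Fact~\ref{tri}.

\medskip\noindent{\it Suppose that $\Sigma$ is a scroll.} By \eqref{scroll} and (ii), $\delta-2\le d+4-\kappa$, so
\begin{equation}\label{kap}
\kappa\le23-\delta .
\end{equation}
We count the pairs $(G,\Sigma)$ through their sections by a fixed general hyperplane $H$. The quartic surface $S=G\cap H$ has only rational double points, and $E=\Sigma\cap H$ is a curve of geometric genus $q\le2$ on it. By \eqref{surfdim}, the pairs $(S,E)$ depend on at most $34+2$ parameters.

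All rulings of $\Sigma$ are transverse to $H$. So $\Sigma$ is determined by $E$ and a splitting of $T_{\PP^4}\to N_{H/\PP^4}$ along $\wt E$. The splittings form an affine space over $H^0(\wt E,T_H(-1))$. This bundle is globally generated of rank $3$ and degree $\delta$, so it has at most $\delta+3$ independent sections. Finally, $S$ and $\Sigma$ determine $G$, because $\Sigma$ lies on no cubic. Therefore $69-\kappa\le39+\delta$, which contradicts \eqref{kap}.

\medskip\noindent{\it Suppose that $A=K_\Sigma+H$ is nef.} By (ii) and adjunction on $\wt\Sigma$,
\begin{equation}\label{AC}
0\le A\cdot C\le n+g-1-\kappa\le 2g-\kappa,\qquad C^2\ge d-2 .
\end{equation}
In particular $\kappa\le4$. By Green's restriction theorem \cite{Gr}, a space of quartic forms of codimension at most $4$ restricts onto all quartic forms on a general hyperplane. Apply this to the tangent space of the family of quartics $G$. It shows that a very general hyperplane section $S$ of $G$ is a very general quartic surface.

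By the Noether--Lefschetz theorem, $E=\Sigma\cap H$ is the complete intersection of $S$ with a surface of some degree $j$. As $H^1_*(\II_E)=0$ and $H^1(\II_\Sigma)=0$, we get $H^1(\II_\Sigma(t))=0$ for all $t\ge0$. So $\Sigma$ lies on a hypersurface of degree $j$, whence $j\ge4$. On the other hand, the Hodge index theorem gives $4j=H^2\le d^2/(d-2)<20$. Thus $H^2=16$, and $\Sigma$ lies on exactly a pencil of quartics. Moreover
\begin{equation}\label{Ksq}
K_\Sigma^2=A^2-2A\cdot H+16\ge16-2A\cdot H .
\end{equation}

If $A\cdot H\ge8$, the Hodge index theorem for $H+2A$ and $C$ gives $48(d-2)\le(d+8)^2$. This is false for $12\le d\le17$. Since $A\cdot H$ is even, it is at most $6$, and so $K_\Sigma^2>0$. The surface is birationally ruled, because $C$ is nef and $K_\Sigma\cdot C<0$. It is therefore rational. Then $K_\Sigma^2\le9$, so $A\cdot H\ge4$, and Riemann--Roch gives
\[
h^0(A)\ge 1+\tfrac12A\cdot H\ge3 .
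\]

By \eqref{AC}, $(A-C)\cdot C<0$, so $H^0(A)$ injects into $H^0(\wt C,A)$. A line bundle of degree at most $2g$ on $\wt C$ has three independent sections only if $g=2$ and its degree is $4$, and then it has exactly three. Hence $A\cdot H=4$, $\kappa=0$ and $n=3$.

By \eqref{Ksq}, $K_\Sigma^2\ge8$. So $\wt\Sigma$ is $\PP^2$ or a Hirzebruch surface, and its automorphism group has dimension at least $6$. A general member of $|H|$ has genus $3$ and degree $16$, so $h^0(H)\le15$. The surfaces $\Sigma$ therefore depend on at most $5\cdot15-1-6=68$ parameters, and the pairs $(G,\Sigma)$ on at most $69$. But $\kappa=0$ and $n>0$, so the general quartic is covered by such surfaces. That requires at least $70$ parameters. This contradiction completes the proof of Proposition~\ref{key}. \qed

\section{Curves spanning hyperplanes}\label{s3}

We prove Theorem~\ref{degen}. Let $\Phi$, $M$ and $C$ be as in Section~\ref{red}, with $d$ arbitrary, and suppose that $C$ spans a hyperplane $H=\PP^3$. It suffices to show that $d\le g+3$. Indeed, a nonplanar curve of degree $d\le5$ has arithmetic genus at most $d-3$, so $C$ is then smooth of degree $g+3$.

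\begin{lem}\label{onquadric}
The curve $C$ lies on a quadric surface.
\end{lem}

\begin{proof}
Suppose not. Then $2d+1-g\ge10$, so $d\ge g+4$. Let $R$ be the coordinate ring of $H$.

\medskip\noindent{\it The infinitesimal condition.} Hyperplanes depend on four parameters. So for fixed $H$, the surfaces $S=F\cap H$ that arise from $\Phi$ fill a subvariety of codimension at most $4$ in $|\OO_H(5)|$. Quintic forms realize all $5$-jets at a point, and a singularity other than $A_1,\dots,A_4,D_4$ imposes at least eight conditions on the $5$-jet. Hence the general such $S$ has only rational double points, and the family is locally analytically trivial near it.

Let $\fa\subset R$ be the saturated ideal of the singular scheme of $S$, and put $\tau=\dim(R/\fa)_5$. The affine tangent space $T\subset R_5$ of the family lies in $\fa_5$. Thus
\begin{equation}\label{tau}
\dim\fa_5/T\le4-\tau,\qquad \dim\fa_2\ge10-\tau .
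\end{equation}

Let $\rho\colon\wt S\to S$ be the minimal resolution, so that $\rho_*T_{\wt S}=T_S$ \cite{BW}. Put $N=N_{\wt S}$. Since $K_{\wt S}=H$, the line bundle $L=K_{\wt C}\otimes N^{-1}$ is $\OO_{\wt C}(1)$ twisted by an effective divisor. The sequence
\[
0\to T_S\to T_{\PP^3}|_S\xrightarrow{\,dF\,}\fa\,\OO_S(5)\to0
\]
gives maps, compatible with multiplication by $R$,
\[
\mu_j\colon\fa_j\to H^1(T_S(j-5))\to H^1(N(j-5))=H^0(L(5-j))^* .
\]
For $j=5$ this is the obstruction to deforming $\wt C\to\wt S$ along with the surface. So $\mu_5(T)=0$ by generic smoothness.

Let $U\subset H^0(L)$ be the annihilator of $\mu_5(\fa_5)$. Its codimension $u$ is at most $4-\tau$. It is nonzero, because $h^0(L)\ge d+1-g\ge5$. By $R$-linearity,
\begin{equation}\label{ann}
\mu_2(\fa_2)\ \text{ annihilates }\ UR_3\subset H^0(L(3)).
\end{equation}

\medskip\noindent{\it The map $\mu_2$ is injective.} Let $Q\ne0$ lie in its kernel. Then local lifts of $Q$ to $T_{\PP^3}(-3)|_S$ can be corrected by local sections of $N(-3)$ so that they glue to a section of $N_{\PP^3}(-3)$. This section is nonzero, since $dF$ sends it to $Q|_C$. As $\deg N_{\PP^3}\le4d+2g-2$, the bundle $N_{\PP^3}(-1)$ has a quotient line bundle of degree at most $2g-2$.

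That line bundle is a quotient of $\mathbb C^4\otimes\OO$, and it has at most two independent sections. So the planes defined by the kernel all contain a fixed line. Each of them also contains the corresponding tangent line of $C$. Projection from the fixed line is therefore constant on $C$, and $C$ is planar. This is a contradiction.

\medskip\noindent{\it The space $UR_3$ has small codimension.} Let $\Gamma$ be a general plane section of $C$. By the lifting theorem of Laudal and Gruson--Peskine \cite{GP}, a space curve of degree at least $6$ whose general plane section lies on a conic lies on a quadric. Hence $h_\Gamma(2)=\min\{d,6\}$.

Let $c_j$ be the codimension of $UR_j$ in $H^0(L(j))$, and let $b_j$ be the codimension of its image in $H^0(L(j)|_\Gamma)$. Then
\[
c_0=u,\qquad c_j\le c_{j-1}+b_j,\qquad b_0\le u+h^1(L(-1))\le u+2 .
\]
The set $\Gamma$ is in uniform position with respect to every fixed nonzero linear series on $\wt C$. So the proof of \eqref{cast} gives
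\[
d-b_{i+j}\ge\min\{d,\ d-b_i+h_\Gamma(j)-1\}.
\]
It follows that $b_1\le u$, $b_2\le1$ and $b_3=0$. Thus $c_3\le2u+1\le9-2\tau$. But \eqref{tau}, \eqref{ann} and the injectivity of $\mu_2$ give $c_3\ge10-\tau$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{degen}]
The quadric of Lemma~\ref{onquadric} is not contained in $F$, so $d\le10$. Quadric surfaces in $\PP^4$ depend on $13$ parameters, and those containing $C$ form a $\PP^{9-h(2)}$. By \eqref{surfdim},
\[
\dim M+9-h(2)\le13+2d+g-1 .
\]
Together with \eqref{dom} and $h_\Gamma(j)\ge\min\{d,2j+1\}$, this yields
\[
\min\{d,7\}+\min\{d,9\}+d\ \le\ h(5)-h(2)\ \le\ 2d+g+3 .
\]
For $8\le d\le10$ this is false, and for $d\le7$ it says that $d\le g+3$.
\end{proof}

\section{Complete families}

\begin{proof}[Proof of Theorem~\ref{complete}]
Let $B$ be the normalization of the complete curve. Let $S\subset B\times F$ be the family over $B$, and $e\colon S\to F$ the projection. Its image is a surface, so $H^2>0$ on $S$. We compute in two ways the degree of the pullback of the diagonal class under
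\[
e\times e\colon S\times_BS\to F\times F .
\]

The scheme-theoretic preimage of the diagonal is the diagonal copy of $S$. Its normal bundle is $T_{S/B}$. Since $c_1(F)=0$ and $c_2(F)=10H^2$, the excess intersection formula \cite[Thm.~6.3]{Fu} gives the degree
\[
c_2(e^*T_F/T_{S/B})=10H^2+K_{S/B}^2 .
\]

For very general $F$, the Hodge structure $H^3(F,\mathbb Q)$ is irreducible, because the monodromy group is Zariski dense in the symplectic group. Since $e^*$ kills $H^{3,0}(F)\neq0$, it kills all of $H^3(F,\mathbb Q)$. So only the part $\frac15\sum_iH^i\otimes H^{3-i}$ of the diagonal class contributes, and the degree is $\frac25\,d\,H^2$. Hence
\[
2(d-25)\,H^2=5\,K_{S/B}^2 .
\]
For a smooth family of curves, $K_{S/B}^2\ge0$. If $g\le2$, the family is isotrivial and $K_{S/B}^2=0$.
\end{proof}

\section{Auxiliary results}

We use the fact that a threefold hypersurface singularity is canonical if it has a surface section that is a rational double point \cite{R}. We count nonnormal hypersurfaces as not canonical.

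\begin{lem}\label{cubics}
The integral cubic threefolds $G$ that are not canonical have codimension $16$. Each has a resolution $Y$ on which $-K_Y\cdot C\le3d-1$ for every curve whose image is nonplanar of degree $d$. For the general member of the unique component of codimension $16$, the map $Y\to\PP^4$ is unramified in codimension one.
\end{lem}

\begin{proof}
A normal cubic surface has only rational double points, unless it is a cone over a smooth plane cubic. So a normal cubic threefold is canonical at its double points. If it has a triple point, it is a cone over a normal cubic surface, and it is canonical unless that surface is also a cone.

Thus $G$ is a cone over a smooth plane cubic ($15$ parameters), or it is nonnormal and hence singular along a plane ($18$ parameters). In both cases it is the birational image of a $\PP^2$-bundle $Y$ over a curve of genus $q\le1$. If $P$ is a fiber, then $-K_Y\equiv3H-(2q+1)P$, and $P\cdot C\ge1$. The general cubic singular along a plane is a general projection of the Segre variety $\PP^1\times\PP^2\subset\PP^5$, which ramifies only along a curve.
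\end{proof}

\begin{lem}\label{quartics}
Consider a family of codimension $\kappa$ of integral quartic threefolds whose general member $G$ is not canonical. Then $\kappa\ge18$. Suppose moreover that a resolution $Y$ is covered by nonplanar curves of degree $d$ and genus at most $2$ with $-K_Y\cdot C>2d$. Then $-K_Y\cdot C\le3d$ and $\kappa\ge42$.
\end{lem}

\begin{proof}
A nonnormal $G$ is singular along a plane, a quadric surface, or a nondegenerate cubic surface. In the first two cases it depends on $6+34$ and $13+19$ parameters. In the third, the surface depends on at most $18$ parameters. It lies on a $\PP^{34}$ of quartics, not all of which are singular along it. So there are at most $51$ parameters in every case, and $\kappa\ge18$.

Now let $G$ be normal and not canonical at a point $x$. It suffices to find $22$ conditions for fixed $x$. Being singular at $x$ is five conditions; write $G=G_2+G_3+G_4$ in affine coordinates centered there. If $G_2$ has rank at least two, there is a surface section of type $A$.

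Rank one is six more conditions, and $G$ is then analytically $u^2+p_3+p_4+\cdots$, with forms $p_i$ in three variables. If $p_3$ is not a cube, there is a section of type $D$. If $p_3=y^3\ne0$ and $y\nmid p_4$, there is a section of type $E_6$. If $p_3=y^3\neq0$ and $y\mid p_4$, we have $11+7+5=23$ conditions. The locus $p_3=0$ is irreducible of codimension $21$. Its general member is canonical, being semi-quasihomogeneous of degree $4$ for the weights $(2,1,1,1)$.

The case $G_2=0$ is $15$ conditions in all. The blow-up of $x$ is then crepant if $G_3\neq0$, so $G$ is canonical if the cubic surface $G_3=0$ has only rational double points. The other cubic forms have codimension at least $7$, except for the irreducible family of those singular along a line, which has codimension $6$. For a general such $G_3$ and a general $G_4$, the blow-up has only nodes along the exceptional divisor, so $G$ is canonical. This proves that $\kappa\ge18$.

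Under the last hypothesis, $K_Y+2H$ is not pseudoeffective. By the classification of Fujita and H\"oring \cite{Ho}, $(Y,H)$ is then birationally equivalent to $\PP^3$, a quadric, the cone over the Veronese surface, or a $\PP^2$-bundle over a curve with linear fibers. As $H^3=4$, only the last two can occur, and for these $K_Y+3H$ is pseudoeffective. Projections of the Veronese cone depend on $19$ parameters.

In the bundle case, $C$ dominates the base. So $G$ comes from a curve of degree $4$ and genus at most $2$ in the Grassmannian of planes. Its normal bundle is globally generated, of rank $5$ and degree at most $22$. By Fact~\ref{tangent} there are at most $27$ parameters, and $\kappa\ge42$.
\end{proof}

Finally, we show that the bound on the genus in Theorem~\ref{main} is optimal.

\begin{prop}\label{sharp}
A general quintic contains a singular integral nonplanar curve of degree $6$ and geometric genus $3$.
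\end{prop}

\begin{proof}
By Theorem~\ref{main} for $(d,g)=(4,1)$, a general quintic has a hyperplane section $Q_1P_1+Q_2P_2=0$, with general quadrics $Q_i$ and general cubics $P_i$. This surface contains the sextics $Q_1-tQ_2=P_2+tP_1=0$. They trace a general line in the affine space of pairs consisting of a quadric and a cubic. The line meets the discriminant hypersurface at general points. These correspond to integral one-nodal sextics of arithmetic genus $4$.
\end{proof}

\end{document}
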